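# THE BALLISTICITY THRESHOLD AND THE COMPLETE EXPANSION OF THE SPEED FOR RANDOM WALKS IN RANDOM ENVIRONMENT AT LOW DISORDER

Claude

*Autonomous unpublished manuscript*

We study the random walk on $\mathbb Z^d$ in an i.i.d. perturbation, of small size $\gamma$, of a homogeneous environment. For $d\ge3$ we make no assumption of drift or of symmetry. We show that the walk is ballistic for every value of the mean drift except exactly one, that it always satisfies a quenched invariance principle, and that its speed has an explicit expansion to all orders in $\gamma$. For $d=2$ we obtain the complete expansion when the mean drift is at least a constant times $\gamma^2$, and a ballisticity criterion below this size.

Consider a random walk in an i.i.d. environment $p_0+\gamma\xi_z$ whose mean drift is $d_0+\gamma d_1$. Under the hypothesis (H) that $d_0\ne0$ or $d_1\neq0$, Sabot [19] proved that for small $\gamma$ the walk is ballistic, with speed
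$$v^\gamma=d_0+\gamma d_1+\gamma^2d_{2,\gamma}+O(\gamma^{3-\varepsilon}).$$
He found the third order when $d_0\ne0$. Campos and Ramírez [9] later expanded the invariant measure of the environment seen from the walker, under a similar hypothesis.

Less is known for smaller drifts. Take a perturbation of size $\gamma$ of the simple random walk. Sznitman [21] proved ballisticity when the mean drift exceeds $\gamma^{5/2-\varepsilon}$ for $d=3$, or $\gamma^{3-\varepsilon}$ for $d\ge4$; see [12, 17] for refinements. In that regime Laurent, Ramírez, Sabot and Saglietti [15] bounded the speed from above. They left open whether a drift $\gamma^{3-\varepsilon}$ suffices for $d=2,3$. In the other direction, Bricmont and Kupiainen [8] proved diffusive behavior for isotropic laws when $d\ge3$, and Baur and Bolthausen [1] treated exit laws under reflection symmetry. Absolutely continuous invariant measures are known for balanced walks, for classes of ballistic walks [2, 6] and for Dirichlet environments [20]. The recent preprint [16] shows that directional transience implies ballisticity. It does not determine which environments are transient, and we do not use it.

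The main step here is the construction, for $d\ge3$ and at any low disorder, of an invariant density with moments of high order. It combines three known ideas. The first is the control of a field by its sensitivity to one site, as in quantitative homogenization [13]. The second is the bound on the relative Fisher information of two stationary diffusions by the $L^2$ distance between their drifts (cf. [4]), which we localize by De Giorgi's truncation. The third is concentration of the distance to a good set, in the spirit of Talagrand, by the entropy method [7]. The expansion uses the self-energy resummation familiar in physics; formal weak-disorder series go back to Derrida and Luck [10].

## 1. Statement of the results

Let $d\geq2$, $\mathcal V=\{\pm e_1,\dots,\pm e_d\}$ and $H=\{\delta\in\mathbb R^{\mathcal V}:\sum_e\delta(e)=0\}$. For a function $f$ on $\mathbb Z^d$ we write
$$\nabla f(x)=(f(x+e)-f(x))_{e\in\mathcal V},\qquad \delta\cdot\nabla f=\sum_e\delta(e)\nabla_ef.$$
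The gradient of the identity is $\mathbf e=(e)_{e\in\mathcal V}$. For $w\in\mathbb R^d$ we set $\hat w(e)=\frac12w\cdot e$, so that $\hat w\in H$ and $\hat w\cdot\mathbf e=w$.

Fix $\kappa>0$, and let $\mathcal P_\kappa$ be the set of probability vectors on $\mathcal V$ with entries at least $\kappa$. Take $s\in\mathcal P_{3\kappa}$ with $s(e)=s(-e)$. The vector $p_w=s+\hat w$ has drift $w$. We consider the environments
$$\omega(z)=p_b+\gamma\eta(z),\qquad b\in\mathcal B=\{b:p_b\in\mathcal P_{2\kappa}\},\quad\gamma>0,$$
where the $\eta(z)$ are i.i.d. and centered, with law $\nu$ on $H\cap[-2,2]^{\mathcal V}$. We write $\mathbb P$ and $\mathbb E$ for their law and expectation, and $P_x^\omega$ for the law of the walk $(X_n)$. The generator is $Lf=\omega\cdot\nabla f$ and the local drift is $a=\omega\cdot\mathbf e$. The model of [19] corresponds to $p_b=p_0+\gamma\mathbb E\xi$, $\eta=\xi-\mathbb E\xi$ and $b=d_0+\gamma d_1$.

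Unless otherwise stated, constants depend only on $d$, $\kappa$ and the order of the expansion.

**Theorem 1.** *Let $d\ge3$. There is $\gamma_0(d,\kappa)>0$ such that the following holds for $\gamma\le\gamma_0$.*

(i) *For every $b\in\mathcal B$, the environment seen from the walker has an invariant probability $\pi\mathbb P$, with*
$$\|\pi-1\|_2\le C\gamma,\qquad\|\pi\|_q+\|1/\pi\|_q\le C\quad\text{for }1\le q\le c/\gamma .$$
*Almost surely, $X_n/n\to v(b)=\mathbb E[\pi a(0)]$. For almost every $\omega$, the process $(X_{[nt]}-nt\,v(b))/\sqrt n$ converges under $P_0^\omega$ to a Brownian motion with deterministic nondegenerate covariance.*

(ii) *For all $b,b'\in\mathcal B$,*
$$|v(b')-v(b)-(b'-b)|\le C\gamma^2|b'-b|.$$
*There is exactly one $b_c\in\mathcal B$ with $v(b_c)=0$, and $|b_c|\le C\gamma^2$. Thus the walk is ballistic if and only if $b\ne b_c$.*

We now define the coefficients of the expansion. Let $p_w\in\mathcal P_\kappa$, $0<\lambda\le1$ and $g=(\lambda-p_w\cdot\nabla)^{-1}$. Set $\phi_1=g(\eta\cdot\mathbf e)$ and, for $k\ge2$,
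$$d_k^\lambda=\mathbb E[\eta(0)\cdot\nabla\phi_{k-1}(0)],\qquad\phi_k=g\Big(\eta\cdot\nabla\phi_{k-1}-d_k^\lambda-\sum_{j=2}^{k-1}\hat d_j^\lambda\cdot\nabla\phi_{k-j}\Big).\tag{1}$$
Each $d_k^\lambda$ is a finite combination of moments of $\nu$ and of sums of products of Green functions of the homogeneous walk $p_w$. We prove in Section 5 that
$$d_k(w)=\lim_{\lambda\to0}d_k^\lambda(w)$$
exists, provided $w\ne0$ when $d=2$. It is bounded for $d\ge3$, and bounded by a constant times a power of $\log(2/|w|)$ for $d=2$. If $G^{p_w}$ is the Green function of $p_w$ and $J_e=G^{p_w}(e,0)-G^{p_w}(0,0)$, then, with $\eta=\eta(0)$,
$$d_2(w)=\mathbb E[(\eta\cdot\mathbf e)(\eta\cdot J)],\qquad d_3(w)=\mathbb E[(\eta\cdot\mathbf e)(\eta\cdot J)^2].$$
We put
$$T_N(w)=b+\sum_{k=2}^N\gamma^kd_k(w).$$

**Theorem 2.** *Let $N\ge2$. Suppose that $d\ge3$, or that $d=2$ and $|b|\ge K\gamma^2$, where $K=K(\kappa)$ is large. For small $\gamma$, the speed $v$ exists and*
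$$v=b+\sum_{k=2}^N\gamma^kd_k(v)+O(\gamma^{N+1}\ell).$$
*Here $\ell=1$ for $d\ge3$, and $\ell$ is a power of $|\log\gamma|$ for $d=2$. With the same error, $v$ equals the $2N$-th iterate of $T_N$ started at $b$. In particular, for $d\ge3$,*
$$b_c=-\sum_{k=2}^N\gamma^kd_k(0)+O(\gamma^{N+1}).$$
*For $d=2$ the constants may also depend on $\nu$.*

**Theorem 3.** *Let $d=2$ and $N\ge2$, and let $\gamma$ be small, depending on $\kappa,N,\nu$. Suppose that some $w$ with $p_w\in\mathcal P_\kappa$ satisfies $|w|\ge\gamma^N$ and $|T_N(w)-w|\le|w|/2$. Then the walk is ballistic.*

**Corollary.** (a) *In the model of [19], put $d_{k,\gamma}=d_k(d_0+\gamma d_1)$. For $d\ge3$, without hypothesis* (H),
$$v^\gamma=d_0+\gamma d_1+\gamma^2d_{2,\gamma}+\gamma^3d_{3,\gamma}+O(\gamma^4).$$
*For $d=2$ this holds under* (H), *with an error $O(\gamma^4\ell)$.*

(b) *Let $d\ge3$ and $|\omega(0,e)-\frac1{2d}|\le\gamma$ for all $e$. Then $|v-b|\le C\gamma^3$. In particular, the walk is ballistic as soon as $|b|>C\gamma^3$.*

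REMARK 1. Suppose $d\geq3$ and $\nu$ is invariant under $e\mapsto-e$. Then $v(0)=0$ by symmetry, so $b_c=0$. Theorem 1 then contains the nearest-neighbor case of the invariance principle of [8], and shows that every nonzero added drift makes the walk ballistic. Part (ii) is a linear response estimate; compare Guo [14] for balanced and for ballistic environments.

REMARK 2. For $d=2$ and $d_0=0$, the quantity $\gamma^2d_{2,\gamma}$ contains in general a term of order $\gamma^3\log\gamma$. Part (a) of the Corollary shows that this term belongs to the expansion of the speed, as expected in [19, Remark 4]. Part (b) answers the question of [15] for $d=3$.

REMARK 3. Theorem 3 applies when (H) fails and the second-order drift $d_2$ of [19, (5)] is nonzero: take $N=3$ and $w=\gamma^2d_2$. However, for $d=2$ and $|b|<K\gamma^2$ we prove neither the expansion of the speed nor the existence of a sharp threshold. We make no claim about the convergence of the series.

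The paper is organized as follows. Section 2 contains two deterministic estimates on an approximate invariant density. We bound the moments of this density in Section 3 and prove Theorem 1 in Section 4. Section 5 estimates the coefficients (1). Section 6 proves the remaining statements.

## 2. Stability of the approximate density

In this section $\omega$ is any element of $\Omega=\mathcal P_\kappa^{\mathbb Z^d}$, and $0<\lambda\le1$. No constant depends on $\lambda$. Let $G=(\lambda-L)^{-1}$, that is,
$$G(x,y)=\sum_{n\ge0}(1+\lambda)^{-n-1}P_x^\omega(X_n=y),\qquad\text{and let}\qquad\rho(y)=\lambda\sum_xG(x,y).$$
We have $\lambda/2\le\rho\le C\lambda^{-d}$, and $\rho(y)$ is continuous in $\omega$ for the product topology. Moreover
$$(1+\lambda)\rho(y)=\lambda+\sum_e\rho(y-e)\,\omega(y-e,e).\tag{2}$$
Hence $|\nabla\log\rho|\le C$ and, for finitely supported $f$,
$$\sum_x\rho\,Lf=\lambda\sum_x(\rho-1)f.\tag{3}$$
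We denote by $\theta_y(z)$ the orthogonal projection on $H$ of $\frac{\rho(z)}{\rho(y)}\nabla G(\cdot,y)(z)$. Objects associated with a second environment $\tilde\omega\in\Omega$ carry a tilde.

The first lemma is a form of [19, Lemma 1].

**Lemma 1.** *We have $|\theta_y(z)|\le C$. If $\tilde\omega=\omega+\delta\mathbf 1_z$ with $|\delta|\le c$, then $\tilde G(x,y)=(1+O(|\delta|))G(x,y)$ and*
$$\tilde\rho(y)=\rho(y)\big(1+\tau\,\delta\cdot\theta_y(z)\big),$$
*where $\tau=1+O(|\delta|)$ does not depend on $y$.*

PROOF. Let $h(x)=G(x,z)/G(z,z)\le1$. Since $-Lh(z)\le1/G(z,z)$, we have $1-h(z+e)\le1/(\kappa G(z,z))$. The strong Markov property gives $G(x,y)\ge h(x)G(z,y)$. Therefore
$$\nabla_eG(\cdot,y)(z)\ge-\frac{G(z,y)}{\kappa G(z,z)}.$$
Also $LG(\cdot,y)(z)\le\lambda G(z,y)\le G(z,y)/G(z,z)$. By ellipticity these two inequalities give $|\nabla G(\cdot,y)(z)|\le CG(z,y)/G(z,z)$, and so
$$G(x,z)\,|\nabla G(\cdot,y)(z)|\le CG(x,y).$$
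Summing over $x$ bounds $\theta_y(z)$. The resolvent identity reads
$$\tilde G(x,y)-G(x,y)=\tilde G(x,z)\,\delta\cdot\nabla G(\cdot,y)(z).$$
For $y=z$ it gives $\tilde G(x,z)=\tau G(x,z)$, with $\tau^{-1}=1-\delta\cdot\nabla G(\cdot,z)(z)$. Both claims follow. □

From now until the end of Section 4, we assume $d\ge3$. We use the Sobolev inequality $\|f\|_6\le C\|\nabla f\|_2$ for finitely supported $f$ on $\mathbb Z^d$. Set $\langle z\rangle=1+|z|_1$, $\alpha=1/10$, $\varepsilon=1/100$, and
$$\|h\|_\alpha^2=\sum_z\langle z\rangle^{-\alpha}|h(z)|^2,\qquad A(\omega)=\sup_z\ \langle z\rangle^{-\varepsilon}\max\big(\rho(z),1/\rho(z)\big).$$

The point of the next lemma is that only one of the two environments has to be controlled.

**Lemma 2.** *For all $\omega,\tilde\omega\in\Omega$,*
$$|\log\tilde\rho(0)-\log\rho(0)|\le CA(\omega)\,\|\tilde\omega-\omega\|_\alpha.\tag{4}$$
*Moreover, for all $x\in\mathbb Z^d$,*
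$$\sum_z|\theta_0(z)|^2\le CA(\omega)^2,\qquad\sum_z\langle z\rangle^{-\alpha}|\theta_x(z)|^2\le CA(\omega)^2.\tag{5}$$

PROOF. By continuity we may assume that $h=\tilde\omega-\omega$ has finite support. The resolvent identity then shows that $\tilde\rho-\rho$ is summable, and so is $u=\log(\tilde\rho/\rho)$.

Suppose $t=|u(0)|>0$, and let $\sigma$ be the sign of $u(0)$. Put $t_n=2^{-n-1}t$. Let $D_n$ be the connected component of $0$ in $\{\sigma u>t_n\}$. Its cardinality satisfies $1\le V_n\le\|u\|_1/t_n$.

*Step 1: an energy estimate.* Fix $n$. Write $D=D_n$, $k=\sigma t_n$, and
$$\psi=(u-k)\mathbf 1_D,\qquad\varphi=e^{-k}(1-e^{-\psi}).$$
Since $k$ and $\psi$ have the same sign, $\varphi\le1-e^{-\psi}\le\psi$. Also $\tilde\rho\varphi=\rho(e^\psi-1)\ge\rho\psi$. Applying (3) in both environments, we get
$$\sum\tilde\rho\,\tilde L\varphi-\sum\rho\,L\psi=\lambda\sum\big[(\tilde\rho\varphi-\rho\psi)+(\psi-\varphi)\big]\ge0.$$

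Next, for every site $z$ and every $e'\in\mathcal V$,
$$\tilde\rho\,\nabla_{e'}\varphi=\rho\,e^{u-k-\psi}(1-e^{-\nabla_{e'}\psi})\le\rho\,(1-e^{-\nabla_{e'}\psi}).$$
Indeed, there is equality if $z\in D$, or if neither $z$ nor $z+e'$ is in $D$. In the remaining case $\psi(z)=0$, and $u(z)-k$ and $\nabla_{e'}\psi(z)$ have opposite signs.

Combining the last two displays gives
$$\sum_{z,e'}\rho(z)\,\tilde\omega(z,e')\big(e^{-\nabla_{e'}\psi}-1+\nabla_{e'}\psi\big)\le\sum_z\rho\,h\cdot\nabla\psi.$$
As $|\nabla\psi|\le|\nabla u|\le C$, the left side is at least $c\sum\rho|\nabla\psi|^2$. Let $\bar D$ be the union of $D$ and its outer boundary. By the Cauchy–Schwarz inequality,
$$\sum\rho|\nabla\psi|^2\le C\sum_{\bar D}\rho|h|^2.$$

*Step 2: iteration.* The set $D_n$ is connected and contains $0$, so $\langle z\rangle\le2V_n$ on $\bar D_n$. With $A=A(\omega)$, Step 1 yields
$$\|\nabla\psi\|_2^2\le CA^2V_n^{\alpha+2\varepsilon}\|h\|_\alpha^2,\qquad\text{where }\alpha+2\varepsilon\le\tfrac16 .$$
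For $n\geq1$ we have $|\psi|\ge t_n$ on $D_{n-1}$. The Sobolev inequality gives
$$t_n^2V_{n-1}^{1/3}\le CA^2\|h\|_\alpha^2V_n^{1/6}.$$
With $Y=A^2\|h\|_\alpha^2/t^2$, this reads $\log V_{n-1}\le3\log(C4^nY)+\frac12\log V_n$. Since $2^{-n}\log V_n\to0$, iteration gives $0\le\log V_0\le C+6\log Y$. This is (4).

*Step 3: duality.* Apply (4), with $\kappa/2$ in place of $\kappa$, to $\tilde\omega=\omega+rh$, where $h$ is finitely supported and $r\to0$. By Lemma 1,
$$\Big|\sum_zh(z)\cdot\theta_0(z)\Big|\le CA\|h\|_\alpha,\qquad\text{so}\qquad\sum_z\langle z\rangle^\alpha|\theta_0(z)|^2\le CA^2 .$$
Translating $\omega$ by $x$ multiplies $A$ by at most $\langle x\rangle^\varepsilon$. Also $\langle z\rangle^{-\alpha}\le\langle x\rangle^{-\alpha}\langle z-x\rangle^\alpha$. Since $2\varepsilon\le\alpha$, we obtain (5). □

## 3. Moments of the density

We return to the random environment. By stationarity, $\mathbb E\rho(0)=1$. We denote by $\omega^z$ the environment in which $\eta(z)$ is replaced by an independent copy.

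**Proposition 1.** *For $\gamma\le\gamma_0$, uniformly in $\lambda\in(0,1]$ and $b\in\mathcal B$,*
$$\operatorname{Var}\rho(0)\le C\gamma^2,\qquad\mathbb E[\rho(0)^q+\rho(0)^{-q}]\le2e^{Cq}\quad\text{for }1\le q\le c/\gamma.$$

PROOF. Let $m=100(d+1)$. We measure how bad an environment is by
$$\Phi=\sum_x\Phi_x,\qquad\Phi_x=\langle x\rangle^{-d-1}\big(\rho(x)^m+\rho(x)^{-m}\big).$$
Then $\Phi\ge2$ and $A\le\Phi^{1/m}$. We introduce the cost of repairing $\omega$:
$$F(\omega)=\min_{\omega'\in\Omega}\big\{\|\omega'-\omega\|_\alpha^2+\Phi(\omega')\big\}.$$
The expression in braces is lower semicontinuous and $\Omega$ is compact, so the minimum is attained and $F$ is measurable. We have $2\le F\le\Phi$; in particular $F$ is bounded for fixed $\lambda$.

*Step 1: the influence of one site on $F$.* Let $\omega'$ be a minimizer and $h=\omega'-\omega$. Write $\omega^z=\omega+\delta\mathbf 1_z$, so that $|\delta|\le C\gamma$. Using $\omega'$ as a competitor for $\omega^z$ gives
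$$F(\omega^z)-F(\omega)\le\langle z\rangle^{-\alpha}\big(2|h(z)||\delta|+|\delta|^2\big).\tag{6}$$
Exchanging $\omega$ and $\omega^z$, we see that $|F(\omega^z)-F(\omega)|\le C\gamma$.

Suppose now that $|h(z)|\le\gamma$. Then $\omega'(z)$ is at distance at least $\kappa/2$ from the boundary of $\mathcal P_\kappa$. By Lemma 1 and Taylor's formula, for small $\delta\in H$,
$$\Phi(\omega'+\delta\mathbf 1_z)-\Phi(\omega')=\tau\,\delta\cdot\Theta(z)+O\big(|\delta|^2R(z)\big),$$
where, with all quantities evaluated at $\omega'$,
$$\Theta(z)=m\sum_x\langle x\rangle^{-d-1}\big(\rho(x)^m-\rho(x)^{-m}\big)\theta_x(z),\qquad R(z)=\sum_x\Phi_x|\theta_x(z)|^2.$$
Minimality forces $\Theta(z)=-2\langle z\rangle^{-\alpha}h(z)$. Using $\omega'+\delta\mathbf 1_z$ as a competitor for $\omega^z$, we obtain
$$F(\omega^z)-F(\omega)\le C\gamma\langle z\rangle^{-\alpha}|h(z)|+C\gamma^2R(z).$$

Together with (6), this shows that for every $z$, whatever the size of $h(z)$,
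$$\big(F(\omega^z)-F(\omega)\big)_+\le C\gamma\langle z\rangle^{-\alpha}|h(z)|+C\gamma^2\min\big(\langle z\rangle^{-\alpha},R(z)\big).$$
We square, bound the square of the minimum by the product of its arguments, and sum over $z$. By (5), $\sum_z\langle z\rangle^{-\alpha}R(z)\le C\Phi(\omega')A(\omega')^2$. Therefore
$$\sum_z\big(F(\omega^z)-F(\omega)\big)_+^2\le C\gamma^2F(\omega)^{1+2/m}.$$

*Step 2: concentration.* Let $Z=F^{3/4}$ and $Z^z=Z(\omega^z)$. By concavity and Step 1,
$$|Z^z-Z|\le C\gamma,\qquad\sum_z(Z^z-Z)_+^2\le C\gamma^2Z.$$
Let $0<r\le c/\gamma$. We use the tensorization of entropy [7], then Jensen's inequality and exchangeability at each site:
$$\operatorname{Ent}(e^{rZ})\le\sum_z\mathbb E\big[r(Z^z-Z)_+(e^{rZ^z}-e^{rZ})\big]\le C\gamma^2r^2\,\mathbb E[Ze^{rZ}].$$
For $\mathcal H(r)=\log\mathbb Ee^{rZ}$, this says that $(\mathcal H/r)'\le C\gamma^2\mathcal H'$. Integrating from $0$ gives $\mathcal H(r)/r\le\mathbb EZ+C\gamma^2\mathcal H(r)$. Hence
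$$\mathcal H(r)\le2r\,\mathbb EZ\le2r\,\mathbb E\Phi.$$

Now apply (4) with the minimizer $\omega'$ as the controlled environment:
$$|\log\rho(0)|\le\log A(\omega')+CA(\omega')\|h\|_\alpha\le CF^{1/m+1/2}\le CZ.$$
Consequently
$$\mathbb E[\rho(0)^q+\rho(0)^{-q}]\le2\exp(Cq\,\mathbb E\Phi)\qquad\text{for }q\le c/\gamma.\tag{7}$$

*Step 3: bootstrap.* The Efron–Stein inequality, Lemma 1 and (5) give
$$\operatorname{Var}\rho(0)\le C\gamma^2\,\mathbb E[\rho(0)^2A^2]\le C\gamma^2\,\mathbb E\Phi.\tag{8}$$
Let $\Phi_*=2\sum_x\langle x\rangle^{-d-1}$, so that $\mathbb E\Phi=\frac12\Phi_*\mathbb E[\rho(0)^m+\rho(0)^{-m}]$. We have
$$|\rho^m+\rho^{-m}-2|\le C|\rho-1|(\rho^{m+1}+\rho^{-m-1}).$$
If $\mathbb E\Phi\le2\Phi_*$, then (7), (8) and the Cauchy–Schwarz inequality give $\mathbb E\Phi\le\Phi_*(1+C\gamma)$. This is at most $\frac32\Phi_*$ for $\gamma\le\gamma_0$, where $\gamma_0$ does not depend on $\lambda$.

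For fixed $\lambda$, the function $\gamma\mapsto\mathbb E\Phi$ is continuous. It equals $\Phi_*$ at $\gamma=0$, where $\rho\equiv1$. It therefore stays below $\frac32\Phi_*$ on $[0,\gamma_0]$, and (7) and (8) conclude the proof. □

## 4. Proof of Theorem 1

Stationary fields are evaluated at $0$ inside expectations. By (2), every bounded stationary field $f$ satisfies
$$\mathbb E[\rho\,Lf]=\lambda\,\mathbb E[(\rho-1)f].\tag{9}$$
Let $\pi$ be a weak limit point in $L^2(\mathbb P)$ of $\rho(0)$ as $\lambda\to0$. By (9), $Q=\pi\mathbb P$ is invariant. By convexity, $\pi$ inherits the bounds of Proposition 1.

Kozlov's theorem [5, Lecture 1] states that, in an ergodic elliptic environment, an absolutely continuous invariant probability is unique, ergodic and equivalent to $\mathbb P$. Hence $X_n/n\to v=\mathbb E_Q[a]$ almost surely. Moreover
$$|v-b|=\gamma\,|\mathbb E[(\pi-1)\,\eta\cdot\mathbf e]|\le C\gamma^2.\tag{10}$$

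The rest of the theorem follows from an estimate on the corrector
$$\chi_\lambda=G(a-v).$$
Note that $|\chi_\lambda|\le C\gamma/\lambda$ and $\mathbb E_Q\chi_\lambda=0$.

**Lemma 3.** *For $\lambda\in\{1,\frac12,\frac14,\dots\}$,*
$$\mathbb E[(1+\pi)|\nabla\chi_\lambda|^2]\le C\gamma^2,\qquad\mathbb E_Q|\chi_\lambda|^2\le C\gamma^2\lambda^{-0.89}.$$

PROOF. *Step 1.* We claim that
$$S:=\sum_xG(x,0)^2\le CA^4\lambda^{-5/6}.\tag{11}$$
Let $\psi=(G(\cdot,0)-\lambda)_+$. Since $\sum_xG(x,0)=\rho(0)/\lambda\le A/\lambda$, the support $D$ of $\psi$ has at most $A\lambda^{-2}$ points. By the maximum principle, $D$ is empty, or connected and containing $0$.

On $D$ we have $(\lambda-L)\psi\le\mathbf 1_0$. We multiply by $\rho\psi$, sum, and apply (3) to $\psi^2$. This gives $\sum\rho|\nabla\psi|^2\le C\rho(0)\psi(0)$. By the Sobolev inequality,
$$\|\psi\|_6^2\le CA^2|D|^\varepsilon\|\psi\|_6,\qquad\text{so}\qquad\|\psi\|_6\le CA^{2+\varepsilon}\lambda^{-2\varepsilon}.$$
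Now (11) follows from $\|\psi\|_2^2\le\|\psi\|_1^{4/5}\|\psi\|_6^{6/5}$ and $\sum_x\min(G(x,0),\lambda)^2\le A$.

*Step 2.* Let $\mathcal G$ be the event on which $A$, $\pi$ and $1/\pi$ are all at most $\lambda^{-\varepsilon}$. For $q$ fixed and large, Proposition 1 gives
$$\mathbb EA^q\le\sum_z\langle z\rangle^{-\varepsilon q}\,\mathbb E[\rho^q+\rho^{-q}]\le C.$$
Thus $\mathbb P(\mathcal G^c)\le C\lambda^{20}$, after decreasing $\gamma_0$. In each estimate below, the contribution of $\mathcal G^c$ is absorbed using $|\chi_\lambda|\le C\gamma/\lambda$ and the Cauchy–Schwarz inequality.

Put $N_\lambda=1+\|\nabla\chi_\lambda(0)\|_2$. Changing $\omega(z)$ by $\delta$ changes $\chi_\lambda(0)$ by $\tilde G(0,z)\,\delta\cdot(\mathbf e+\nabla\chi_\lambda(z))$. The Efron–Stein inequality, Lemma 1, stationarity and (11) give
$$\operatorname{Var}\chi_\lambda\le C\gamma^2\,\mathbb E\big[S\,(1+|\nabla\chi_\lambda|^2)\big]\le C\gamma^2\lambda^{-0.88}N_\lambda^2.$$
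Since $\chi_\lambda$ is centered under $Q$,
$$\mathbb E_Q|\chi_\lambda|^2\le\mathbb E\big[\pi|\chi_\lambda-\mathbb E\chi_\lambda|^2\big]\le C\gamma^2\lambda^{-0.89}N_\lambda^2.\tag{12}$$

*Step 3.* The field $f=\chi_{\lambda/2}-\chi_\lambda$ solves $(\frac\lambda2-L)f=\frac\lambda2\chi_\lambda$. We multiply by $f$ and use $\mathbb E_Q[L|f|^2]=0$. This gives
$$\mathbb E_Q|\nabla f|^2\le C\lambda\,\mathbb E_Q|\chi_\lambda|^2\le C\gamma^2\lambda^{0.11}N_\lambda^2.$$
Using $\mathcal G$ once more,
$$\mathbb E[(1+\pi)|\nabla f|^2]\le C\gamma^2\lambda^{1/10}N_\lambda^2.\tag{13}$$
In particular $N_{\lambda/2}\le(1+C\gamma\lambda^{1/20})N_\lambda$, so $N_\lambda$ is bounded. We conclude by (12), and by summing the square roots of (13) over dyadic $\lambda$, starting from $|\chi_1|\le C\gamma$. □

*The invariance principle.* We use [18, Theorem 2], which states the following. Suppose that $Q$ is invariant and ergodic, and that $\|E_0^\omega X_n-nv\|_{L^2(Q)}=O(n^\beta)$ for some $\beta<1/2$. Then the quenched invariance principle holds $Q$-a.s. Its covariance is that of the $L^2$ limit, as $\lambda\to0$, of
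$$X_1-a(0)+\chi_\lambda(X_1)-E_0^\omega\chi_\lambda(X_1).$$

Since $a-v=(\lambda-L)\chi_\lambda$, telescoping gives
$$\|E_0^\omega X_n-nv\|_{L^2(Q)}\le(n\lambda+2)\|\chi_\lambda\|_{L^2(Q)}.$$
Taking $\lambda$ of order $1/n$, we get $\beta=0.445$. By Lemma 3, the covariance differs by $O(\gamma)$ from that of $X_1-a(0)$, which is uniformly positive by ellipticity. This proves (i).

*Proof of* (ii). Build the environments with mean drifts $b$ and $b'$ from the same $\eta$, and mark the second with primes. Let $y=b'-b$. Then
$$a'+L'\chi_\lambda=v(b)+y+\lambda\chi_\lambda+\hat y\cdot\nabla\chi_\lambda.$$
We integrate against $\pi'\mathbb P$ and use $\mathbb E\nabla\chi_\lambda=0$:
$$v(b')-v(b)-y=\mathbb E[\pi'\lambda\chi_\lambda]+\mathbb E[(\pi'-1)\,\hat y\cdot\nabla\chi_\lambda].$$
The field $\lambda\chi_\lambda$ is bounded and tends to $0$ in probability, so the first term vanishes in the limit. The second is at most $C\gamma^2|y|$, by Lemma 3 and the bound $\|\pi'-1\|_2\le C\gamma$.

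Hence $v$ is injective on $\mathcal B$. By (10), the map $b\mapsto b-v(b)$ is a contraction of the ball $\{|b|\le C\gamma^2\}\subset\mathcal B$ into itself. Its fixed point is $b_c$. □

## 5. Estimates on the coefficients

In this section $d\ge2$ and $p_w\in\mathcal P_\kappa$. Let
$$\Lambda=\int_{[-\pi,\pi]^d}\frac{du}{\lambda+|u|^2}.$$
It is bounded for $d\ge3$, and is $O(\log(2/\lambda))$ for $d=2$. A quantity is called *moderate* if it is at most $C\Lambda^n$, where $C$ and $n$ depend only on $d$, $\kappa$ and the order under consideration.

**Proposition 2.** *The quantities $|d_k^\lambda|$, $\|\nabla\phi_k(0)\|_2$ and $\sqrt\lambda\,\|\phi_k(0)\|_2$ are moderate. For $d\ge3$, $d_k^\lambda$ converges as $\lambda\to0$. For $d=2$ and $w\ne0$, it converges and*
$$|d_k^\lambda(w)-d_k(w)|\le C\lambda|w|^{-C}.\tag{14}$$

Taking for $\lambda$ a large power of $|w|/2$ in (14) gives the logarithmic bound announced in Section 1.

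Given a partition of $\{1,\dots,n\}$, call an interval *closed* if it is a nonempty union of blocks. Call the partition *prime* if no proper subinterval is closed.

**Lemma 4.** *For a prime partition, nonnegative functions $K_1,\dots,K_{n-1}$ on $\mathbb Z^d$, and any index $j$,*
$$\sum_x\prod_{i<n}K_i(x_{i+1}-x_i)\le\|K_j\|_\infty\prod_{i\ne j}\|K_i\|_2.$$
*The sum is over the $(x_1,\dots,x_n)$ which are constant on blocks and have $x_1=0$.*

PROOF. Form the multigraph whose vertices are the blocks, with one edge for each pair $(i,i+1)$ and one for $(n,1)$. Every cut contains a positive even number of edges. A cut with two edges would produce a proper closed interval. So every cut has at least four edges.

Delete the edges $(n,1)$ and $(j,j+1)$. Every partition of the vertices into $r$ classes is still crossed by at least $2(r-1)$ edges. By the theorem of Nash-Williams and Tutte [11], this condition gives two edge-disjoint spanning trees. We bound the factors outside these trees by their suprema, recalling that $\|K\|_\infty\le\|K\|_2$. We then apply the Cauchy–Schwarz inequality to the two trees. □

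PROOF OF PROPOSITION 2. *Step 1: resummation.* We work with formal power series in $\gamma$, and subscripts denote coefficients. Let
$$\Gamma=\nabla g,\qquad\zeta=\gamma\eta-\sum_{k\ge2}\gamma^k\hat d_k^\lambda .$$
The recursion (1) says that $\sum_k\gamma^k\phi_k=gf$, where
$$f=\sum_{n\ge0}(\zeta\cdot\Gamma)^n\,\zeta\cdot\mathbf e,\qquad\mathbb Ef=0.$$
Each term is a word in the letters $\eta$ and $-\hat d_j^\lambda$, joined by lines $\Gamma$. We expand expectations in cumulants. This gives a sum over partitions of the letters. A block is either a single letter $-\hat d_j^\lambda$, or a set of at least two letters $\eta$ at a common site, weighted by a bounded cumulant. All sums converge absolutely, since $\lambda>0$.

Let $\Sigma$ be the sum of the terms of $\mathbb E\sum_n(\zeta\cdot\Gamma)^n\zeta\cdot$ which have no closed proper initial interval. It is a convolution operator from $\mathbb R^{\mathcal V}$-valued functions to scalar functions. The sum of all the terms is $\Sigma+\Sigma\Gamma\Sigma+\cdots$. Since $\Gamma$ annihilates constants,
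$$\Sigma\,\mathbf e=\mathbb Ef=0.\tag{15}$$

Put $\bar g=\sum_{r\ge0}g(\Sigma\Gamma)^r$ and $\bar\Gamma=\nabla\bar g$. In a term of $\Sigma$, the maximal proper closed intervals are disjoint, nonadjacent, and contain neither end of the word. Removing them leaves a prime partition. Summing over the removed intervals shows that $\Sigma$ is the sum over prime partitions, with lines $\bar\Gamma$ in place of $\Gamma$.

Thus $\Sigma_k=-\hat d_k^\lambda\cdot{}+\Sigma_k'$. Here $\Sigma_k'$ is a finite sum of prime terms which contain only letters $\eta$ and lines $\bar\Gamma_j$ with $j\le k-2$. By (15), $d_k^\lambda=\Sigma_k'\mathbf e$.

*Step 2: induction.* We show that $\sum_x\langle x\rangle|\Sigma_k(x)|$ is moderate. Assume this for orders below $k$, and let $j<k$.

The Fourier symbol of $g^{-1}$ is $\Delta(u)=\lambda+1-\sum_ep_w(e)\exp(iu\cdot e)$. It satisfies
$$|\Delta|\ge c(\lambda+|u|^2+|w\cdot u|),\qquad|\partial_u\Delta|\le C(|u|+|w|).$$
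The mean of $(\lambda+|u|^2+|w\cdot u|)^{-2}$ on the sphere $|u|=t$ is at most
$$\frac{C}{(\lambda+t^2)(\lambda+t^2+|w|t)}.\tag{16}$$

The symbol of $\Sigma_j\nabla$ is $\sigma_j(u)=\sum_e\widehat\Sigma_j(u,e)(\exp(iu\cdot e)-1)$. The function $\widehat\Sigma_j$ is bounded and Lipschitz, with moderate constants, and $\sum_e\widehat\Sigma_j(0,e)e=0$ by (15). Hence $|\sigma_j|/|u|^2$ and $|\partial_u\sigma_j|/|u|$ are moderate.

The symbol of $\bar g_j$ is a finite sum of terms $\sigma_{j_1}\cdots\sigma_{j_r}/\Delta^{r+1}$. Up to moderate factors, it is bounded by $1/|\Delta|$, and its gradient by $(|u|+|w|)/|\Delta|^2$. Again up to moderate factors, and using (16) in the second line,
$$\|\bar\Gamma_j\|_2^2+\lambda\|\bar g_j\|_2^2\lesssim\int\frac{\lambda+|u|^2}{|\Delta|^2}\,du\le C\Lambda,$$
$$\sup_x\,\langle x\rangle|\bar\Gamma_j(x)|\lesssim\int\Big(\frac1{|\Delta|}+\frac{|w||u|}{|\Delta|^2}\Big)du\le C\Lambda.$$

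In a term of $\Sigma_k'$ we write $\langle x_n-x_1\rangle\le\sum_i\langle x_{i+1}-x_i\rangle$. We apply Lemma 4 with the weighted line as the distinguished one. Thus $\sum_x\langle x\rangle|\Sigma_k'(x)|$ is moderate. So is $d_k^\lambda=\Sigma'_k\mathbf e$, and the induction is complete.

For $d\ge3$, the symbols of the $\bar\Gamma_j$ are dominated by $C/|u|\in L^2$. The same induction shows that, as $\lambda\to0$, $\bar\Gamma_j$ converges in $\ell^2$ and $\Sigma_k$ converges in $\ell^1$. Hence $d_k^\lambda$ converges.

*Step 3: second moments.* Let $Y=Bf(0)$, where $B=\sqrt\lambda\,g$ or $B=\Gamma_e$. We expand the expectation of the product of two coefficients of $Y$. We write the two words end to end, the first one backward. By translation invariance, the two factors $B$ merge into one convolution kernel, the *middle line*, which joins the first letters of the two words.

A term in which a proper final interval of one word is closed vanishes, because $\Gamma$ annihilates constants. The terms in which a whole word is closed add up to a product of expectations, which is zero. We discard both kinds.

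In the other terms, we sum over the maximal closed intervals contained in a single word. This replaces $g$ by $\bar g$ in all lines. We are left with finitely many terms in which every closed interval contains the middle line. The ordinary lines have moderate $\ell^2$ norm. By the Cauchy–Schwarz inequality, the middle line has moderate $\ell^\infty$ norm.

The smallest closed interval $I$ is prime. By Lemma 4, with the middle line distinguished, summing over the sites of $I$ gives a kernel of moderate $\ell^1$ norm between the two ends of $I$. If $I$ contains all the letters, the term is moderate.

Otherwise both words have letters outside $I$, since no closed interval lies in a single word. We convolve the kernel with the two adjacent lines. This gives a new middle line of moderate $\ell^\infty$ norm, and we repeat the argument with fewer letters.

*Step 4: the limit for $d=2$.* We use the expression $d_k^\lambda=\Sigma_k'\mathbf e$ before resummation. Write each line as $\sum_n(1+\lambda)^{-n-1}\nabla P_n$, where $P_n$ is the $n$-step kernel of $p_w$. The symmetrization in [19, Section 4] gives
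$$P_n(x,y)\le e^{\beta\cdot(y-x)}(1-c|w|^2)^n,\qquad\beta_i=\tfrac12\log\frac{p_w(e_i)}{p_w(-e_i)}.$$
No proper initial interval is closed. So every line lies between two letters of the same block, and hence on a directed cycle of sites.

Consider the line with the largest time $n$. Along its cycle the factors $e^{\beta\cdot(y-x)}$ cancel, and the other lines are bounded. The product of all lines is thus at most $C(1-c|w|^2)^n$. There are at most $C(n+1)^C$ choices of sites and times with largest time $n$. The product of the discount factors is $1+O(\lambda(n+1))$. Summing over $n$, and treating the letters $\hat d_j^\lambda$ with $j<k$ by induction, we get convergence and (14). □

## 6. Proofs of Theorems 2 and 3

Fix $N$ and $w$. Let $T_N^\lambda$ be $T_N$ with $d_k^\lambda$ in place of $d_k$. Set $y=T_N^\lambda(w)-w$ and $\phi=\sum_{k\le N}\gamma^k\phi_k$. We have
$$\omega=p_w+\sum_{j\le N}\gamma^j\zeta_j+\hat y .$$
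By (1), it follows that
$$a+L\phi=T_N^\lambda(w)+r,\qquad r=\lambda\phi+\hat y\cdot\nabla\phi+\sum_{\substack{j,k\le N\\ j+k>N}}\gamma^{j+k}\zeta_j\cdot\nabla\phi_k.\tag{17}$$
The field $\phi$ is bounded and stationary. Proposition 2 gives
$$\|r(0)\|_2\le C\Lambda^n\big(\sqrt\lambda+\gamma|y|+\gamma^{N+1}\big).\tag{18}$$

Let $\mathcal W=\{w:|w-b|\le K\gamma^2/2\}$. Since $|J_e|\le1/\kappa$, the coefficient $d_2$ is bounded. So, under the hypotheses of Theorem 2, $T_N$ maps $\mathcal W$ into itself when $K$ is large and $\gamma$ is small.

We shall prove that $v\in\mathcal W$ and that, for $w\in\mathcal W$,
$$|v-T_N(w)|\le C\gamma^{1/2}|T_N(w)-w|+C\gamma^{N+1}\ell.\tag{19}$$
By the triangle inequality, this implies
$$|v-T_N(w)|\le C\gamma^{1/2}|v-w|+C\gamma^{N+1}\ell .$$
Theorem 2 follows by taking $w=v$, and by iterating from $w=b$.

*Dimension $d\ge3$.* We have $v\in\mathcal W$ by (10). Integrating (17) against $\pi\mathbb P$ gives $|v-T_N^\lambda(w)|\le\|\pi\|_2\|r\|_2$. We use (18) and let $\lambda\to0$. This proves (19).

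*Dimension $d=2$.* We replace the invariant density by a local bound. Write $G_\mu$ and $\rho_\mu$ for the objects of Section 2 with parameter $\mu$.

**Lemma 5.** *Let $|b|\ge K\gamma^2$ and $R\geq1$. If $f\ge0$ depends only on the sites of $U=[-R,R]^2$, then for all $\mu\in(0,1]$,*
$$\mathbb E[\rho_\mu f]\le C|b|^{-2}R^2\|f\|_2.$$

PROOF. Call a bounded weight $W>0$ *tame* if changing $\eta$ at one site multiplies it by $1+O(\gamma)$. By Lemma 1, $WG_\mu(0,z)$ is then tame as well.

Kalikow's formula, in the version [19, Proposition 1], holds for any law on $\Omega$. Applied to the law proportional to $W\mathbb P$, it gives $\mathbb E[WG_\mu(0,0)]=\mathbb E[W]\,G^*_\mu(0,0)$. Here $G^*_\mu$ is the Green function of the deterministic environment
$$\omega^*(z)=\frac{\mathbb E[WG_\mu(0,z)\,\omega(z)]}{\mathbb E[WG_\mu(0,z)]}=p_b+O(\gamma^2).$$
For $K$ large, the drift of $\omega^*$ in the direction of $b$ is everywhere at least $|b|/2$. So one step of this walk multiplies the mean of $e^{-c\,b\cdot X_n}$ by at most $1-c'|b|^2$. Hence $G^*_\mu(0,0)\le C|b|^{-2}$. We use this for $W$ and then for $WG_\mu(0,0)$:
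$$\mathbb E[WG_\mu(0,0)^2]\le C|b|^{-4}\,\mathbb EW.$$

Now take $W=\mu\sum_xE_x^\omega[(1+\mu)^{-H_U}]$, where $H_U$ is the hitting time of $U$. This weight is tame by [19, Lemma 1], applied to the walk stopped on $U$. It does not depend on the sites of $U$. Moreover
$$\rho_\mu(0)\le WG_\mu(0,0),\qquad W\le2\sum_{z\in U}\rho_\mu(z).$$
By the Cauchy–Schwarz inequality and independence,
$$\mathbb E[\rho_\mu f]\le\mathbb E[Wf^2]^{1/2}\,\mathbb E[WG_\mu(0,0)^2]^{1/2}\le C|b|^{-2}R^2\|f\|_2.\qquad\square$$

For $|b|\ge K\gamma^2$, Kalikow's condition holds by [19, Lemma 2]. The speed $v$ therefore exists [22], and by Abel summation $v=\lim_{\mu\to0}\mathbb E[\rho_\mu a]$. Since $\rho_\mu(0)$ is tame, $v=b+O(\gamma^2)$, so $v\in\mathcal W$. By (9) and (17),
$$v-T_N^\lambda(w)=\lim_{\mu\to0}\mathbb E[\rho_\mu r].$$

Take for $\lambda$ a large power of $\gamma$. By (14), we can ensure that $\sqrt\lambda\le\gamma^{N+1}$, and that $|T_N^\lambda(w)-T_N(w)|\le\gamma^{N+1}$ whenever $|w|\ge\gamma^N$. This covers $\mathcal W$, and $\Lambda=O(|\log\gamma|)$.

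We need the following classical fact. Every polynomial $Y$ of degree at most $N+1$ in finitely many $\eta(z)$ satisfies
$$\|Y\|_q\le C(\nu,N,q)\,\|Y\|_2\qquad(q\geq 2).\tag{20}$$
To see it, reveal the sites one by one. Each martingale increment has the form $\sum_ih_i(\eta(z))Y_{z,i}$. Here $(h_i)$ is a fixed finite orthonormal family of bounded centered polynomials, and the $Y_{z,i}$ are polynomials of lower degree in the earlier sites. Burkholder's inequality and induction on the degree give (20). By approximation, (20) also holds for $r$ and $\nabla\phi$.

Let $R=\lambda^{-2}$, and let $r'$ be the conditional expectation of $r(0)$ given the sites of $U$. Since $g(x,x')\le\lambda^{-1}(1+\lambda)^{-|x-x'|_1}$, the difference $r(0)-r'$ is uniformly smaller than any power of $\gamma$. By Jensen's inequality, Lemma 5 and (20),
$$\mathbb E[\rho_\mu|r'|]\le(C\gamma^{-4}R^2)^{1/q}\|r'\|_{2q}\le C\gamma^{-1/4}\|r\|_2,$$
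provided $q$ is large. With (18), this gives
$$|v-T_N(w)|\le C\gamma^{1/2}|T_N(w)-w|+C\gamma^{N+1/2}.$$
We apply this with $N+1$ in place of $N$, and use $|T_{N+1}-T_N|\le C\gamma^{N+1}\ell$ on $\mathcal W$. This proves (19), and Theorem 2. □

PROOF OF THEOREM 3. We use the criterion of [3], in the form recalled in [15, Section 2]. For $e\in\mathcal V$ and a unit vector $e^\perp$ orthogonal to it, let
$$B_M=\{x:-M/2<x\cdot e<M,\ |x\cdot e^\perp|<25M^3\}.$$
Consider the starting points $x\in B_M$ with $x\cdot e\ge M/2$ and $|x\cdot e^\perp|<M^3$. Suppose that for one $M\ge M_0(\kappa)$, and from each such point, the annealed probability of leaving $B_M$ elsewhere than through $\{x\cdot e\ge M\}$ is at most $M^{-36}$. Then the walk is ballistic.

Keep the above choice of $\lambda$. Since $|T_N(w)|\ge|w|/2$, we can choose $e$ with $T_N^\lambda(w)\cdot e\ge|w|/3$. By Proposition 2, (18) and (20), for every $q$,
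$$\|r\|_q\le C_q\gamma^{3/4}|w|,\qquad\|\nabla\phi\|_q\le C_q\gamma^{3/4}.$$
The supremum of $|\phi|$ is at most a power of $1/\gamma$. Let $M$ be an even integer of the order of a large power of $1/\gamma$, so that $|\phi|\le M^{1/2}$ and $|w|\ge M^{-1/4}$. By Markov's inequality with $q$ large, outside an event of probability $M^{-40}$ we have $|r|\le|w|/6$ and $|\nabla\phi|\le1$ on all of $B_M$.

In such an environment, (17) shows that $(X_n+\phi(X_n))\cdot e-n|w|/6$, stopped at the exit from $B_M$, is a submartingale with bounded increments. By Azuma's inequality, with probability at least $1-e^{-cM^{0.3}}$,
$$(X_n-X_0)\cdot e\ge n|w|/6-2M^{0.9}$$
for all $n\le M^{3/2}$ up to the exit time. The walk then leaves $B_M$ before time $M^{3/2}$. It cannot do so through the back, and it has no time to reach the lateral sides. The criterion is satisfied. □

PROOF OF THE COROLLARY. With $\lambda=0$ in $\Delta$, we have
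$$J_e=(2\pi)^{-d}\int\frac{\exp(iu\cdot e)-1}{\Delta(u)}\,du .$$
The derivatives of $J$ in $w$ and $s$ are bounded by $C\int|u|^2|\Delta|^{-2}du$. By (16), this is $O(1)$ for $d\ge3$ and $O(\log(2/|w|))$ for $d=2$. Since $|v-b|\le C\gamma^2$, part (a) follows from Theorem 2 with $N=3$.

In (b), $p_v$ is within $C\gamma$ of the simple random walk, for which $J_e=-1$ for all $e$. Since $\eta(0)\in H$, we get $d_2(v)=O(\gamma)$. Theorem 2 with $N=2$ concludes the proof. □
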